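# Average flow time in broadcast scheduling: a tight integrality gap and nearly tight approximability

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a randomized $O(\log n)$-approximation for minimizing average flow time in broadcast scheduling with $n$ pages, without speed augmentation. The previous best ratio was $\tilde O(\log^{1.5} n)$. Our bound holds against the natural linear program, whose integrality gap is therefore $\Theta(\log n)$. We also raise the hardness of approximation from $\log^{1/2-\delta}n$ to $\log^{1-\delta}n$, and to $\Omega(\log n/\log\log n)$ under the Exponential Time Hypothesis. Parts of the algorithm resemble the way Im and Sviridenko control congestion in $\alpha$-point rounding.

## 1. Introduction

A server holds $n\ge2$ pages and broadcasts at most one page in each slot $t=1,2,\dots$. A request $(p,r)$ for page $p$ is released at an integer time $r\ge0$. It is served in the first slot $t>r$ in which $p$ is broadcast, and its *flow time* is $t-r$. All requests are known in advance. The goal is to minimize their average flow time.

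A *fractional schedule* consists of numbers $x_{p,t}\ge0$ with $\sum_p x_{p,t}\le1$ for every $t$. Write $x_p(s,t]=\sum_{s<u\le t}x_{p,u}$ and
$$F_x(p,r)=\sum_{t\ge r}\bigl(1-x_p(r,t]\bigr)^+ .$$
For integral $x$ this is the flow time. Let $\mathrm{LP}$ be the minimum over fractional schedules of the average of $F_x$ over the requests. This is the natural time-indexed relaxation, and $1\le \mathrm{LP}\le\mathrm{OPT}$. Logarithms are to base 2.

### Previous results

The problem was introduced by Kalyanasundaram, Pruhs and Velauthapillai [10], and Erlebach and Hall [8] proved it NP-hard. The known approximation ratios are as follows.

| Authors | Ratio |
|---|---|
| Bansal, Charikar, Khanna and Naor [2] | $O(\sqrt n)$ |
| Bansal, Coppersmith and Sviridenko [4] | $O(\log^2n/\log\log n)$ |
| Bansal, Charikar, Krishnaswamy and Li [3] | $\tilde O(\log^{1.5}n)$ |

The authors of [3] also proved an $\Omega(\log n)$ integrality gap and $\Omega(\log^{1/2-\delta}n)$ hardness. To our knowledge, their three bounds were the best known.

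### New results

**Theorem 1.** For every $\varepsilon\in(0,1]$, a randomized algorithm with expected polynomial running time finds a schedule whose expected average flow time is at most
$$(1+\varepsilon)\,\mathrm{LP}+O(\varepsilon^{-1}\log n).$$
In particular, there is an $O(\log n)$-approximation, and the integrality gap is $\Theta(\log n)$.

**Theorem 2.** No polynomial-time algorithm approximates average flow time within

1. any constant, unless $\mathrm P=\mathrm{NP}$;
2. $O(\log^{1-\delta}n)$ for any fixed $\delta\in(0,1)$, unless NP has quasi-polynomial-time algorithms;
3. $c\log n/\log\log n$, for an absolute constant $c>0$, unless the Exponential Time Hypothesis (ETH) fails.

The same holds for randomized algorithms under the randomized versions of these assumptions.

### Approach and credit

In $\alpha$-point rounding, a page is tentatively broadcast whenever its cumulative fractional mass passes a point of $\alpha+\mathbb Z$. This preserves expected flow times, but it overloads some intervals.

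Im and Sviridenko [9] studied two other objectives, maximum flow time and throughput, and controlled the overload in two ways. They made it depend on few random variables. They also freed a small fraction of the slots, so that overload is absorbed nearby and concentration is needed only locally.

For throughput, freeing slots is always cheap. For flow time it can be very expensive, because the next broadcast of a page may be far away. We therefore free capacity at a varying rate. Each unit of a page's mass gets a label $\lambda$, and a fraction of about $2^{-\lambda}/\log n$ of it is freed. The key fact is that each page's timeline can be cut cheaply into blocks whose labels *sum* to $O(\log n)$.

A small label gives a lot of free capacity, so only short intervals matter. A large label occurs only a few times per block, so its overload can be made to depend on few variables. Label $\lambda$ contributes a delay of roughly $\sqrt{\lambda\log n}$. Summing over powers of two up to $O(\log n)$ gives $O(\log n)$.

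We use several known ideas. Blocks with separate offsets, followed by a first-in-first-out queue, come from [4]. The connection with discrepancy of permutations, in both directions, comes from [3]. Regrouping variables whenever their number halves is due to Bohus [6]. The random walk and its potential function follow Bansal and Garg [5] and Bansal [1]. The algorithm relies on one external theorem.

**Theorem A** ([5], in the form stated in [1]). Let $W\subseteq\mathbb R^d$ be a subspace of dimension at most $3d/4$. There is a positive semidefinite $d\times d$ matrix $U$ such that $Uw=0$ for all $w\in W$ and
$$U_{ii}\le1\ \text{ for all } i,\qquad \operatorname{tr}U\ge d/8,\qquad U\preceq8\operatorname{diag}(U).$$

The matrix is found by semidefinite programming. As in [1, 5], we suppress numerical precision in computing $U$ and $U^{1/2}$.

## 2. A rounding lemma

Let $\Lambda\ge64$ be a power of two, and put $\eta_\lambda=2^{-\lambda}/\Lambda$. A *block system* consists of finitely many blocks. Each block has:

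- a finite set of *options* $v$, with probabilities $z^0_v$ summing to 1;
- an ordered list of *cells*, with *labels* in $\{1,2,4,\dots\}$ summing to at most $\Lambda$.

Each option owns exactly one *token* in each cell of its block, except that it may own none in the last cell. A token has a slot and inherits the label of its cell. Within a block, the slot of any token in an earlier cell is at most the slot of any token in a later cell. In the application, an option is a choice of offset and its tokens are the resulting broadcasts.

Let $z$ be a vector indexed by options. For a set $I$ of tokens, let $z(I)$ be the sum, over the tokens in $I$, of the $z$-value of the owner. Let $I_\lambda(s,t]$ be the set of tokens with label $\lambda$ and slot in $(s,t]$. Define
$$\operatorname{load}_z(s,t]=\sum_\lambda z(I_\lambda(s,t]),\qquad 
\operatorname{cap}(s,t]=\sum_\lambda(1+\eta_\lambda)\,z^0(I_\lambda(s,t]).$$

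**Lemma 3.** Suppose $\operatorname{cap}(s,t]\le t-s$ for all $s\le t$. In expected polynomial time we can choose one option per block, with indicator vector $Z$, such that $\mathbb E Z=z^0$ and, for every $r\ge0$,
$$\mathbb E\ \max_{t\ge r,\ 0\le s\le t}\Bigl(\operatorname{load}_Z(s,t]-\operatorname{cap}(s,t]-\frac{t-r}{\Lambda}\Bigr)=O(\Lambda).$$

The rest of this section proves the lemma.

### 2.1 Windows

For each label $\lambda$, define the following parameters. Their dependence on $\lambda$ is left implicit.
$$J=\lambda+4\log\Lambda,\qquad M=2^J,\qquad \tau=4\Lambda/\lambda,\qquad B=2\tau(J+1).$$
Since $\Lambda\ge64$,
$$6B\le48\Lambda(2+4\log\Lambda)\le\Lambda^3=\eta_\lambda M.\tag{1}$$

Sort the tokens of label $\lambda$ by slot. Break ties by the position of the cell in its block, and then arbitrarily. Within a block, all tokens of an earlier cell then precede all tokens of a later cell.

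Cut this list greedily into *bundles* of $z^0$-mass in $[1,2)$; the last bundle may be lighter. Cut the list of bundles into *windows* of $M$ bundles; the last window may be shorter. Every window except the last has $z^0$-mass at least $M$.

### 2.2 The walk

Let $\nu$ be the total number of options, and set $\zeta=1/(2\nu\Lambda)$ and $\gamma=\zeta/\nu$. Start from $z=z^0$.

An option is *alive* if both it and some other option of its block have value greater than $\zeta$. A token is alive if its owner is. Only alive options will change, so the alive set only shrinks.

A window with $A$ alive tokens has *level* $-1$ if $A<\tau$. Otherwise its level is $\min\{J,\lfloor\log(A/\tau)\rfloor\}$. Levels never increase. An *epoch* of a window is a maximal run of steps during which its level is constant. At the start of each epoch we fix the window's *groups*:

- At level $J$, the groups are its bundles.
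- At level $j$ with $0\le j<J$, we cut the window into $2^j$ intervals, each containing at most $2\tau$ alive tokens.
- At level $-1$, there are no groups.

At all times a window with $A$ alive tokens has at most $A/\tau$ groups.

Suppose $d>0$ options are alive. We require the next update to preserve the sum of $z$ on every block, and to preserve $z(G)$ for every group $G$. The blocks impose at most $d/2$ nontrivial equations. To count groups, charge $1/\tau=\lambda/(4\Lambda)$ to each alive token of label $\lambda$. Each alive option is charged at most $1/4$, so there are at most $d/4$ groups.

Theorem A therefore applies to the span of these equations. Update the alive coordinates by
$$\Delta=\gamma\,U^{1/2}\xi,\qquad \xi\text{ uniform in }\{-1,1\}^d.$$

We have $|\Delta_v|\le\gamma\sqrt\nu\le\zeta$. Hence $z$ remains a probability vector on every block, and $\|\Delta\|_1\le1$. Each step increases $\|z\|_2^2$ by at least $\gamma^2/8$ in expectation, and $\|z\|_2^2\le\nu$. So after at most $8\nu/\gamma^2$ steps in expectation, no option is alive. Call the final vector $z^*$. The walk is a bounded martingale, so $\mathbb Ez^*=z^0$.

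Finally, sample one option per block according to $z^*$. Then $\mathbb EZ=z^0$. Each block has at most one value above $\zeta$, so
$$\mathbb E\bigl[\|Z-z^*\|_1\mid z^*\bigr]=\sum_v2z_v^*(1-z_v^*)\le4\nu\zeta=2/\Lambda .$$
Each option owns at most $\Lambda$ tokens. Thus the expected maximum of $|\operatorname{load}_Z-\operatorname{load}_{z^*}|$ over all intervals is at most 2. It suffices to prove the bound of Lemma 3 for $z^*$.

### 2.3 The error in one window

For a window $W$, let $D_W$ be the maximum of $|z^*(P)-z^0(P)|$ over the at most $M$ nonempty prefixes $P$ of $W$ that consist of whole bundles. We show that
$$D_W\le B\ \text{ always},\qquad \mathbb ED_W\le150\sqrt\tau\,(J+1).\tag{2}$$

Fix such a prefix $P$. At level $J$, the value $z(P)$ does not change. Consider one of the at most $J+1$ other epochs. Then $P$ is a union of groups and one further interval $I$, possibly empty. The interval $I$ has at most $2\tau$ alive tokens at the start of the epoch, and only $z(I)$ can change.

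Consider the cells of one block that meet $I$. Each of them, apart from the first and the last, has all its tokens in $I$ and is not the last cell of the block. Such a cell contributes exactly 1 to $z(I)$ at all times. Hence, throughout the epoch, a step changes $z(P)$ by
$$\sum_{v\in S}a_v\Delta_v,\qquad\text{where } a_v\in\{1,2\}\text{ and }\sum_{v\in S}a_v\le2\tau .$$
The set $S$ and the coefficients $a_v$ are fixed at the start of the epoch. So the whole epoch changes $z(P)$ by at most $2\tau$, which proves $D_W\le B$.

For the expectation, fix $\theta=\pm1/(150\sqrt\tau)$ and let
$$\Psi=\theta\bigl(z(P)-z^0(P)\bigr)+150\,\theta^2\sum_{v\in S}z_v(1-z_v),$$
where $S=\emptyset$ at level $J$. Put $q=\sum_{v\in S}\Delta_v^2\le1$. With $S$ held fixed, a step changes $\Psi$ by
$$Y=\sum_{v\in S}c_v\Delta_v-150\,\theta^2q,\qquad c_v=\theta a_v+150\,\theta^2(1-2z_v).$$
Since $150|\theta|\le1$, we have $|c_v|\le3|\theta|$ and $|Y|\le1$. Conditioning on the past and using $U\preceq8\operatorname{diag}(U)$ gives
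$$\mathbb EY=-150\,\theta^2\,\mathbb Eq,\qquad 
\mathbb EY^2\le2\cdot8\cdot9\,\theta^2\,\mathbb Eq+2\theta^2\,\mathbb Eq=146\,\theta^2\,\mathbb Eq .$$
Therefore $\mathbb Ee^Y\le1+\mathbb EY+\mathbb EY^2\le1$.

Introducing the set $S$ of a new epoch raises $\Psi$ by at most $150\theta^2\cdot2\tau/4=1/300$. So $\exp(\Psi-i/300)$ is a nonnegative supermartingale starting at a value at most 1, where $i\le J+1$ counts the epochs below level $J$ begun so far. It follows that
$$\mathbb E\exp\bigl(\theta(z^*(P)-z^0(P))\bigr)\le e^{(J+1)/300}.$$
Summing over the prefixes and the two signs of $\theta$ gives
$$\mathbb Ee^{|\theta|D_W}\le2^{J+1}e^{(J+1)/300}\le e^{J+1}.$$
Jensen's inequality completes the proof of (2).

### 2.4 Free capacity makes the error local

Fix $\lambda$. Number its windows $1,2,\dots$ and write $D_i$ for their errors, with $D_i=0$ for indices out of range. Let $h(t)$ be the window containing the last token with slot at most $t$, or 0 if there is no such token. We claim that $I=I_\lambda(s,t]$ satisfies
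$$z^*(I)-(1+\eta_\lambda)z^0(I)\le4+2D_{h(t)-1}+2D_{h(t)}.\tag{3}$$

Assume $I$ is nonempty and meets the windows $g,\dots,h$, where $h=h(t)$. Extending $I$ to whole bundles adds $z^0$-mass at most 4. Hence
$$z^*(I)\le z^0(I)+4+2\sum_{i=g}^hD_i .$$
This gives (3) if $h-g\le1$. Otherwise $z^0(I)\ge(h-g-1)M$, and by (1) and (2),
$$2\sum_{i=g}^hD_i\le6B(h-g-1)\le\eta_\lambda z^0(I).$$
So (3) holds in both cases.

Now let $t\ge r$. If $h(t)\ge h(r)+2$, then all tokens of window $h(r)+1$ have slots in $(r,t]$. In that case $t-r\ge\operatorname{cap}(r,t]\ge M$, so $4B\le\eta_\lambda(t-r)$. Otherwise $h(t)\in\{h(r),h(r)+1\}$. In either case the right side of (3) is at most
$$4+2\bigl(D_{h(r)-1}+D_{h(r)}+D_{h(r)+1}\bigr)+\eta_\lambda(t-r).$$

These three windows are not random and do not depend on $s$ or $t$. Sum over the labels, using $\sum_\lambda\eta_\lambda\le1/\Lambda$ and (2). The expectation in Lemma 3 is at most
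$$2+\sum_{\lambda\in\{1,2,4,\dots,\Lambda\}}O\Bigl(\sqrt{\Lambda\lambda}+\sqrt{\Lambda/\lambda}\,\log\Lambda\Bigr)=O(\Lambda).\qquad\blacksquare$$

## 3. Rounding a fractional schedule

**Proposition 4.** Let $x$ be a fractional schedule with $x_{p,t}=1/n$ for all $p$ and all $t>T$. Let $H=T+2n$, and let $k\ge1$ be an integer. In expected time polynomial in $H$ and $k$, we can sample a schedule in which every request $(p,r)$ with $r\le T$ has expected flow time at most
$$\bigl(1+O(1/k)\bigr)F_x(p,r)+O(k\log H).$$

In Sections 3.1–3.3 we fix one page and omit it from the notation. Any $H$ consecutive slots contain $x$-mass at least 2, so $1\le F_x(r)\le H$ for all $r$. Our definitions cover the infinite timeline, but the algorithm uses only a prefix of length $O(kH)$.

### 3.1 Segments and labels

Cut the timeline into *segments*, starting from $b=0$. Given the left endpoint $b$, define
$$a=\min\{t:x(b,t]\ge2\},\qquad b'=\min\{t>a:F_x(t)\le t-a\}.$$
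The segment is $(b,b']$, and $a$ is its *anchor*. The next segment starts at $b'$. Every segment has length at most $2H$ and mass at least 2. By construction,
$$F_x(r)>r-a\quad\text{for }a\le r<b',\qquad F_x(b')\le b'-a.\tag{4}$$

For a slot $u$, let $u^+=\min\{t:x(u,t]\ge2\}$.

**Lemma 5.** Each segment can be cut into intervals, called *stretches*, each of mass less than 3 and with a label in $\{1,2,4,\dots\}$, so that the following hold.

1. The labels of the stretches in a segment sum to at most $C_0\log H$, for an absolute constant $C_0\ge1$.
2. If slot $u$ lies in a stretch of label $\lambda$, and $r<u$ satisfies $x(r,u-1]<1$, then $u^+-u\le2^\lambda F_x(r)$.

*Proof.* For $i\ge0$, let $e_i=\min\{t\ge a:x(a,t]\ge i\}$ and $d_i=e_i-a$. Each slot has mass at most 1, so
$$i\le x(a,e_i]<i+1,\qquad i\le d_i\le iH.$$
Let $m$ be the least index with $e_m\ge b'$. The stretches are $S_0=(b,a]$ and $S_i=(e_{i-1},\min\{e_i,b'\}]$ for $1\le i\le m$. Each has mass less than 3.

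Set $R_i=H$ for $i\le2$, and $R_i=d_{i+3}/d_{i-2}$ for $i\ge3$. Give $S_i$ the least label that is at least $\log R_i$. This label is at most $1+2\log R_i$.

For $i<m$, the inequality $x(e_i,e_{i+2}]>1$ and (4) give
$$d_i<F_x(e_i)\le\min\{H,\ d_{i+2}-d_i\}.$$
Thus $d_i<H$ and $d_{i+2}>2d_i$ for $i<m$, so $m=O(\log H)$. By telescoping,
$$\sum_{i=0}^m\log R_i\le3\log H+5\log d_{m+3}=O(\log H).$$
This proves part 1.

For part 2, let $u\in S_i$. If $i\le2$, then $u^+-u\le H\le R_iF_x(r)$.

Suppose $i\ge3$. Since $x(a,u-1]\ge i-1$ and $x(r,u-1]<1$, we have $e_{i-2}\le r<b'$. So $F_x(r)>d_{i-2}$ by (4). Also $u\le e_i$ and $x(e_i,e_{i+3}]>2$, so $u^+\le e_{i+3}$. Hence $u^+-u\le d_{i+3}\le R_iF_x(r)$. ∎

### 3.2 Freeing capacity

Let $\Lambda$ be the least power of two that is at least $\max\{64,\,4C_0k\log H\}$. For a slot $u$ in a stretch of label $\lambda$, put
$$y_u=\frac{x_u}{1+\eta_\lambda}.$$
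Since $y\ge x/2$, every segment has $y$-mass at least 1.

**Lemma 6.** For every $r\ge0$, we have $F_x(r)\le F_y(r)\le(1+2/\Lambda)F_x(r)$.

*Proof.* The first inequality holds because $y\le x$. For the second, let $t_j=\min\{t:x(r,t]\ge j\}$ for $j=1,2$. The terms of $F_y(r)$ with $t\ge t_2$ vanish. For $r\le t<t_2$,
$$(1-y(r,t])^+\le(1-x(r,t])^++\sum_{r<u\le\min\{t,t_1\}}(x_u-y_u).$$
Every $u\in(r,t_1]$ satisfies $x(r,u-1]<1$ and $t_2\le u^+$. If its stretch has label $\lambda$, then $x_u-y_u\le 2^{-\lambda}x_u/\Lambda$. Summing over $t$ and applying Lemma 5(2) gives
$$F_y(r)-F_x(r)\le\sum_{r<u\le t_1}(x_u-y_u)(u^+-u)\le\frac{F_x(r)}\Lambda\,x(r,t_1]\le\frac{2F_x(r)}\Lambda.\qquad\blacksquare$$

### 3.3 Blocks and offsets

Number the segments $1,2,\dots$ and choose a uniformly random residue modulo $k$. End a *block* after every segment whose number has that residue. Keep the blocks up to the one containing slot $T+1$, and one more.

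Consider a block with $y$-mass $\mu\ge1$. For $w\in(0,\mu]$, let $\operatorname{slot}(w)$ be the first slot by which the block has accumulated $y$-mass at least $w$. An offset $\alpha\in(0,1]$ produces a *tentative broadcast* at $\operatorname{slot}(w)$ for every $w\in(\alpha+\mathbb Z)\cap(0,\mu]$.

**Lemma 7.** Suppose that, conditional on the blocks, the tentative broadcasts of each block are distributed as for a uniform offset, and those of any two consecutive blocks are independent. Then a request released at $r\le T$ has expected tentative flow time at most $(1+4/k)F_y(r)$.

*Proof.* Condition on the blocks. An interval $(s,t]$ inside one block contains no tentative broadcast with probability $(1-y(s,t])^+$.

Let $b'$ be the end of the block containing slot $r+1$, and let $q=(1-y(r,b'])^+$. The next block is independent of this one and has mass at least 1. So the expected tentative flow time is at most
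$$F_y(r)+qF_y(b').$$

Let $a$ be the anchor of the segment ending at $b'$. Lemma 6 and (4) give $F_y(b')\le2(b'-a)$. The definition of $F_y$ gives $q(b'-r)\le F_y(r)$, and (4) gives $(r-a)^+\le F_x(r)\le F_y(r)$. Therefore
$$qF_y(b')\le2q(b'-r)+2(r-a)^+\le4F_y(r).$$

Finally, $q=0$ unless $b'$ is the end of the *segment* containing slot $r+1$, because otherwise $(r,b']$ contains a whole segment. That segment ends a block with probability $1/k$. ∎

### 3.4 Proof of Proposition 4

Condition on the blocks of all pages. We put them in the form required by Section 2.

- The options of a block are the classes of offsets that produce the same list of broadcasts. Their number is at most the block's length plus one. The probability $z^0_v$ is the measure of the class.
- The cells of a block of mass $\mu$ are the intervals $(c-1,\min\{c,\mu\}]$ for $c=1,\dots,\lceil\mu\rceil$.
- An option's token in a cell is the broadcast it produces there.
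- A cell's label is the largest label of a stretch containing $\operatorname{slot}(w)$ for some $w$ in the cell.

A stretch has mass less than 3, so it meets at most four cells. By Lemma 5(1), the cell labels of a block sum to at most $4C_0k\log H\le\Lambda$.

The tokens of page $p$ in slot $t$ have total $z^0$-mass at most $y_{p,t}$. Their labels are at least the label of the stretch containing $t$, and $\eta_\lambda$ decreases with $\lambda$. So they contribute at most $x_{p,t}$ to $\operatorname{cap}$.

Form one block system from the odd-numbered blocks of all pages, and a second from the even-numbered blocks. Their capacities satisfy
$$\operatorname{cap}_1(s,t]+\operatorname{cap}_2(s,t]\le t-s.\tag{5}$$
Apply Lemma 3 to the two systems independently. Consecutive blocks of a page lie in different systems, so the hypothesis of Lemma 7 holds.

To obtain a feasible schedule, add each tentative broadcast to a first-in-first-out queue in its slot. In every slot, after these additions, send the oldest broadcast in the queue. Let $N(s,t]$ be the number of tentative broadcasts in $(s,t]$. By induction, the queue length after slot $t$ is
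$$Q(t)=\max_{0\le s\le t}\bigl(N(s,t]-(t-s)\bigr).$$
A tentative broadcast in slot $t$ is therefore sent during $[t,t+Q(t)]$.

Consider a request released at $r$ and tentatively served in the random slot $C$. Let $\Xi_1,\Xi_2$ be the maxima in Lemma 3 for this $r$ in the two systems. By (5),
$$Q(C)\le\Xi_1+\Xi_2+2(C-r)/\Lambda.$$
This holds for every outcome, so the dependence between $C$ and the queue does not matter. By Lemmas 3, 6 and 7, the expected flow time is at most
$$(1+2/\Lambda)^2(1+4/k)F_x(p,r)+O(\Lambda).$$
Since $k\le\Lambda=O(k\log H)$, the proposition follows. ∎

## 4. Proof of Theorem 1

It remains to make the horizon polynomial in $n$. If $\varepsilon<1/n$, round robin gives flow time at most $n<1/\varepsilon$ and we are done. Otherwise let $k=\lceil C/\varepsilon\rceil$ for a large constant $C$, and let $K=kn^2=O(n^3)$.

Choose a uniformly random residue modulo $K$, and call the positive integers with that residue *breakpoints*. Together with 0, they divide the release times into *frames* $[\beta,\beta')$.

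For each frame containing a request, solve the relaxation for that frame's requests alone. The optimal total costs sum to at most the optimal total fractional cost of the whole instance.

A frame's solution may be assumed to use only the slots in $(\beta,\beta'+n]$. Indeed, earlier mass is useless. After $\beta'$, only the first unit of each page is useful, and these units can be shifted left into $n$ slots. So each relaxation has polynomial size. Apply Proposition 4 to each solution, with time origin $\beta$ and $T=K+n$. Here $\log H=O(\log n)$.

In the slots $(\beta,\beta']$, follow the schedule of that frame, with one change. If the previous frame contains a request, modify the slots $(\beta,\beta+n]$ as follows. Keep the last broadcast of each page that occurs in them, and fill the other slots with the missing pages. Every page is then broadcast in these $n$ slots.

Take a request released at $r\in[\beta,\beta')$ with flow time $F$ in its frame's schedule. Its flow time can increase in only two ways.

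- It was served in the modified slots. It is still served in them, so the increase is at most $n$. In this case $r<\beta+n$.
- It was served after $\beta'$. It is now served by $\beta'+n$, so the increase is at most $n$. This is at most $F/k$ unless $r>\beta'-kn$.

So the new flow time is at most $(1+1/k)F$, plus $n$ if $r\in(b-kn,\,b+n)$ for some breakpoint $b$. This last event has probability at most $2kn/K=2/n$. The expected average flow time is therefore at most
$$(1+O(1/k))\,\mathrm{LP}+O(k\log n).\qquad\blacksquare$$

The same proof applies to the weighted average, with arbitrary nonnegative weights on the requests.

## 5. Hardness

For a coloring $\chi:E\to\{-1,1\}$, write $\chi(S)=\sum_{e\in S}\chi(e)$. The *discrepancy* of $\chi$ on a family of permutations of $E$ is the maximum of $|\chi(P)|$ over all prefixes $P$ of these permutations.

We first prove a large hardness gap for twelve permutations, and then transfer it to broadcast scheduling.

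### 5.1 Twelve permutations

We reduce from Not-All-Equal 3SAT (NAE-3SAT), which is NP-complete [13]. Starting from a set-splitting problem follows Charikar, Newman and Nikolov [7]. The recursive potential is inspired by Newman, Neiman and Nikolov [12]. Cancellation by reversed orders is McGarvey's device [11].

**Lemma 8.** Given an NAE-3SAT formula with $s\ge2$ clauses and an integer $k\ge1$, we can construct in time $s^{O(k)}$ twelve permutations of a set $E$, of even size at least 8, such that:

- if the formula is satisfiable, some coloring has $\chi(E)=0$ and discrepancy at most 2;
- otherwise, every coloring has discrepancy at least $k/9$.

*Proof.* **Three partitions.** Add a new variable to each clause as a fourth literal. The original formula is NAE-satisfiable if and only if some assignment makes exactly two literals true in every new clause.

For the $i$th occurrence of a variable $u$, create two elements $u_i$ and $\bar u_i$. Let $V$ be the resulting set of $8s$ elements. Define three partitions of $V$:

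- $\mathcal P_1$ consists of the pairs $\{u_i,\bar u_i\}$.
- $\mathcal P_2$ consists of the pairs $\{\bar u_i,u_{i+1}\}$, with indices taken cyclically.
- $\mathcal P_3$ has two parts for each clause: the four elements representing its literals, and their four partners in $\mathcal P_1$.

The colorings that sum to zero on all parts of $\mathcal P_1$ and $\mathcal P_2$ correspond exactly to truth assignments. So the formula is satisfiable if and only if some coloring of $V$ sums to zero on every part of all three partitions.

**Recursion.** We define sets $E_k$ with permutations $\pi_{q,\sigma}$ and $\pi'_{q,\sigma}$, for $q\in\{1,2,3\}$ and $\sigma\in\{+1,-1\}$. Let $E_0=\emptyset$.

The set $E_k$ is the disjoint union of a copy of $V$ and of *children* $G_{q,\sigma,S}$, one for each $q$, $\sigma$ and $S\in\mathcal P_q$. Each child is a copy of $E_{k-1}$. There are $20s$ children, so $|E_k|\le(28s)^k$, and $|E_k|$ is even.

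For fixed $(q,\sigma)$, divide $E_k$ into *units*. For each $S\in\mathcal P_q$, one unit consists of $S$ and $G_{q,\sigma,S}$. In this unit $S$ comes first if $\sigma=+1$ and last if $\sigma=-1$. Every other child is a unit by itself.

The permutation $\pi_{q,\sigma}$ lists the units in a fixed order. The permutation $\pi'_{q,\sigma}$ lists them in the reverse order, without reversing the inside of any unit. In each of the twelve permutations, every child is listed according to its own permutation of the same name. Take $E=E_k$.

**Satisfiable case.** Color every copy of $V$ so that all parts sum to zero. Then every child sums to zero, and so does $E$. A prefix consists of whole parts, whole children, and at most one initial piece of a part or of a child. By induction, its sum has absolute value at most 2.

**Unsatisfiable case.** Define
$$\Phi_k(\chi)=\sum_\pi\ \max_{P\text{ prefix of }\pi}\bigl(\chi(P)-\chi(E_k\setminus P)\bigr),$$
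where the sum is over the twelve permutations and the empty prefix is allowed. We show by induction that $\Phi_k(\chi)\ge4k$ for every $\chi$. The case $k=0$ is trivial.

In the top copy of $V$, some part $S\in\mathcal P_q$ has $\chi(S)\ne0$. Since $|S|$ is even, $|\chi(S)|\ge2$. Let $\sigma$ be the sign of $\chi(S)$, and let $G=G_{q,\sigma,S}$. In each permutation, take everything before $G$ followed by a maximizing prefix of $G$. This gives
$$\Phi_k(\chi)\ge\Phi_{k-1}(\chi|_G)+\sum_\pi\bigl(\chi(\text{before }G\text{ in }\pi)-\chi(\text{after }G\text{ in }\pi)\bigr).$$

In each of the six pairs of permutations, an element outside the unit of $G$ lies once before $G$ and once after it, so it cancels. The unit of $G$ contains other elements only for the pair $(q,\sigma)$, where it contains $S$. The sum therefore equals $2\sigma\chi(S)\ge4$, which completes the induction.

Each of the twelve terms of $\Phi_k$ has the form $2\chi(P)-\chi(E)$, which is at most three times the discrepancy. So the discrepancy is at least $4k/36=k/9$. ∎

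### 5.2 From permutations to schedules

The next reduction is a version of the one in [3]. We include a full proof.

**Lemma 9.** Given twelve permutations of a set $E$ of even size $m\ge8$, we can construct in time polynomial in $m$ a broadcast instance and a number $U$ such that:

1. If some coloring has $\chi(E)=0$ and discrepancy at most 2, then some schedule has total flow time at most $100U$.
2. If some schedule has total flow time at most $KU$, then some coloring has discrepancy at most $466(K+2)+1$.

*Proof.* Let $L=25$, $U=m^{L+1}$ and $w_i=m^{L-i}$. The timeline consists of stage 1, wall 1, stage 2, wall 2, and so on up to wall $L$. Stage $i$ occupies the slots $(s_i,\,s_i+m/2+2]$, with $s_1=0$. Wall $i$ has $m^i$ slots.

Stages $2j-1$ and $2j$ use the $j$th permutation, and stage 25 uses any permutation. A *batch* is a set of identical requests. The requests are as follows.

- Every element of $E$ is a page. In stage $i$, the element in position $h$ receives a batch of $w_i$ requests at time $s_i+\lceil h/2\rceil-1$.
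- Every slot $t$ of wall $i$ has its own new page, which receives a batch of $w_{i-1}$ requests at time $t-1$.

**Part 1.** In stage $i$, broadcast the $m/2$ elements of color $(-1)^i$ in the order of the permutation, sending the $j$th in slot $s_i+j+2$. Its position is at most $2j+2$, so its batch has already been released. Broadcast each wall page in its own slot. After the last wall, broadcast all of $E$.

Each wall costs $m^iw_{i-1}=U$. A request of stage $i$ is served in that stage or within $m$ slots after wall $i$, so its flow time is at most $m^i+2m\le3m^i$. Each stage therefore costs at most $3U$. The total is at most $4LU=100U$.

**Part 2.** Call a request *pending at $t$* if it is released by time $t$ and not served by slot $t$. The total flow time is the sum over $t$ of the number of pending requests. So wall $i$ has a slot $t_i$ at which at most $KU/m^i=Kw_{i-1}$ requests are pending. In particular, at most $K$ batches from stages $1,\dots,i-1$ and walls $1,\dots,i$ are pending at $t_i$. Put $t_0=0$ and $\kappa=K+2$.

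For any $u\le t_i$, all but at most $K$ of the pages belonging to wall slots in $(u,t_i]$ are broadcast in $(u,t_i]$. Hence
$$\#\{\text{broadcasts of elements of }E\text{ in }(u,t_i]\}\le\#\{\text{stage slots in }(u,t_i]\}+K.\tag{6}$$

Let $B_i$ be the set of elements broadcast in $(t_{i-1},t_i]$. Let $A_i\subseteq B_i$ be the set of elements whose stage-$i$ batch is served by $t_i$. By (6), $|B_i|\le m/2+\kappa$.

For $i\le24$, all but at most $K$ elements of $E\setminus A_i$ lie in $B_{i+1}$. Thus
$$m/2-2\kappa\le|A_i|\le m/2+\kappa\qquad(i\le24).\tag{7}$$
For $i\le23$, we obtain in turn
$$|B_{i+1}\setminus A_{i+1}|\le3\kappa,\qquad |E\setminus(A_i\cup A_{i+1})|\le4\kappa,\qquad |A_i\cap A_{i+1}|\le6\kappa .$$
So $A_{i+1}$ differs from $E\setminus A_i$ in at most $10\kappa$ elements. Consequently, for $i\le24$, the set $A_i$ differs in at most $230\kappa$ elements from $A_1$ if $i$ is odd, and from $E\setminus A_1$ if $i$ is even.

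Fix $i\le24$ and $0\le j\le m/2$. The stage-$i$ batches in positions after $2j$ are released no earlier than $s_i+j$. By (6) with $u=s_i+j$, at most $m/2-j+\kappa$ of those elements lie in $A_i$. By (7), the first $2j$ positions contain at least $j-3\kappa$ elements of $A_i$.

Each permutation is used in one odd and one even stage among the first 24. So its first $2j$ positions contain at least $j-233\kappa$ elements of $A_1$, and at least $j-233\kappa$ elements of $E\setminus A_1$. Color $A_1$ with $+1$ and the rest with $-1$. This coloring has discrepancy at most $466\kappa+1$. ∎

### 5.3 Proof of Theorem 2

Lemmas 8 and 9 turn a formula with $s$ clauses into a broadcast instance of size $s^{O(k)}$. The optimal total flow time is at most $100U$ if the formula is satisfiable. Otherwise it is $\Omega(k)\,U$, for all sufficiently large $k$. The gap is thus $\Omega(k)$, while $\log n=O(k\log s)$.

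1. Take $k$ to be a large constant. The reduction runs in polynomial time.
2. Take $k=\lceil(\log s)^{1/\delta}\rceil$. The reduction runs in quasi-polynomial time, and $\log^{1-\delta}n=O(k^{1-\delta^2})=o(k)$.
3. Take $k=\lceil s^{1/4}\rceil$. Then $\log n/\log\log n=O(k)$, so for small enough $c$ the approximation algorithm decides NAE-3SAT in time $2^{O(s^{1/4}\log s)}$. By the standard linear-size reduction, a 3SAT formula on $v$ variables becomes an NAE-3SAT formula with $O(v^3)$ clauses. We would then solve 3SAT in time $2^{o(v)}$, contradicting ETH. ∎

The construction also recovers the $\Omega(\log n)$ integrality gap of [3]. Fix an unsatisfiable formula and let $k$ grow, so that $\log n=O(k)$. In every stage, send half of each element in the slot after its release, and treat the walls and the end as in Lemma 9(1). This fractional schedule costs at most $100U$, whereas every integral schedule costs $\Omega(k)\,U$.

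The integrality gap is therefore determined up to a constant factor. A factor of $O(\log\log n)$ remains between the approximation ratio and the hardness under ETH.
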